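\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainresult}{Theorem (Main Result)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ad}{\operatorname{ad}}

\title{Asymptotic Localization of Energy for Weakly Coupled, Anharmonic Lattices in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
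This paper studies energy transport in a lattice of weakly coupled rotors or anharmonic oscillators at positive temperature. The lattice has arbitrary dimension and size, and carries no disorder. It is proved that the frequency of each site stays frozen for longer than any inverse power of the coupling $\eps$. The Green--Kubo conductivity, cut off at that time or regularized by a correspondingly weak noise, is at most $\exp(-|\log\eps|^{2-o(1)})$ for rotors and $\exp(-|\log\eps|^{3/2-o(1)})$ for the $\varphi^4$ lattice. This settles the higher dimensional case and the $\varphi^4$ case left open by De Roeck and Huveneers, and improves their bound for the rotor chain. The proof uses perturbed test functions whose correctors solve Poisson equations for the uncoupled flow, together with a confinement estimate for resonant motion.
\end{abstract}

\section{Introduction}

Our purpose is to show that energy transport in a weakly coupled anharmonic lattice is absent to all orders in the coupling. The two examples to keep in mind are the $\varphi^4$ lattice and the rotor lattice on a finite set $\Lambda\subset\Z^d$,
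\begin{equation}\label{eq:examples}
H=\sum_x\Big(\frac{p_x^2}2+\frac{q_x^4}4\Big)+\frac\eps2\sum_{x\sim y}(q_x-q_y)^2,
\qquad
H=\sum_x\frac{p_x^2}2-\eps\sum_{x\sim y}\cos(q_x-q_y).
\end{equation}
The initial condition is drawn from the Gibbs measure at a fixed temperature. For small $\eps$ the phases of the sites are fast variables and their energies are slow variables. The energy current is centered with respect to the fast motion.

When each site is randomized by an energy conserving noise, energy is exchanged on the timescale $\eps^{-2}$ \cite{LO12}, and a conductivity of order $\eps^2$ is expected \cite{BHLLO15}. In Eq.~\ref{eq:examples} the uncoupled sites are integrable, and neighbors typically have different frequencies. The question is then whether any power of $\eps$ produces transport. The obstacle to a negative answer is that resonant spots occur with positive density. The motion inside a spot may be chaotic, and it may create new resonances next to the old ones.

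The question matters because these are two of the standard models for Fourier's law, and because weak coupling is equivalent to high temperature. Simulations of the $\varphi^4$ chain have been fitted by a power of the temperature \cite{AK00}. For a disordered chain, on the other hand, a non-rigorous analysis of Arnold diffusion predicts transport coefficients of the form $\exp(-C|\log\eps|^3)$ \cite{Bas11}.

Several kinds of rigorous stability results are available. Nekhoroshev's theorem \cite{Nek77,Pos93} freezes all actions for exponentially long times, but its exponents vanish as the number of sites grows. In \cite{BFG88} infinitely many sites are allowed, for localized initial data. At positive energy density, \cite{CM12} constructs an extensive adiabatic invariant for a weakly coupled chain at low temperature. Correctors are used in \cite{HM09,CE16} to compute the slow loss of energy of fast sites in short chains with heat baths. For oscillators with random frequencies, transport slower than any power is proved in \cite{Huv13}, and a quantum lattice without disorder is treated in \cite{DH14}.

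The closest work is that of De Roeck and Huveneers \cite{DH15}. For the one dimensional rotor chain and a discrete nonlinear Schr\"odinger chain, they write the current as a time derivative plus a remainder of order $\eps^n$, for each fixed $n$. They expect the same in higher dimensions, but their proof cuts the chain at a non-resonant bond. It also uses that the interaction has finitely many harmonics in the angles, which fails for the $\varphi^4$ chain. To our knowledge both cases have remained open. We take from \cite{DH15} the formulation of the problem and the overall plan: keep the resonant terms in a normal form, construct mollified functions of the actions that those terms preserve, and discard multiple resonances as improbable.

Our construction resembles the perturbed test function method, in the form used by Beeson, Namachchivaya and Perkowski \cite{BNP20} for multiscale filtering. There a centered drift of intermediate size is removed by a corrector that solves a Poisson equation, and such a solution is a time integral of the fast semigroup. We integrate along the fast flow in the same way, with a frequency filter as in \cite{HW05}. These correctors remain smooth at a quartic oscillator at rest, where action-angle variables are singular. Two further steps are needed. We prove a confinement estimate that uses only the monotonicity of the frequency, since the Hessian of the quartic energy in the action is unbounded. We then replace the cut of the chain by an average over random clusters, which works in any dimension.

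\begin{mainresult}
Consider either model in Eq.~\ref{eq:examples}, in any dimension. Let $L=\log(1/\eps)$, and let $r=\exp(-cL^2/\log L)$ for rotors and $r=\exp(-cL^{3/2}/\sqrt{\log L})$ for oscillators. Uniformly in the volume, the Green--Kubo conductivity at time $t$ is at most $C(t^{-1}+r^2t)$. With probability at least $1-r$, the frequency of a given site changes by at most $\eps^c$ up to time $1/r$.
\end{mainresult}

Section~\ref{sec:problem} gives the models and the full statement. Section~\ref{sec:prelim} collects estimates on the fast flow, the correctors and the Gibbs measure. Section~\ref{sec:main} proves confinement and decomposes the current. Section~\ref{sec:remark} discusses the assumptions and what the theorem does not give.

\section{Problem Statement}\label{sec:problem}

Let $\Lambda\subset\Z^d$ be finite. We write $x\sim y$ for nearest neighbors in $\Lambda$, and $B(x,\ell)$ for the sites of $\Lambda$ within sup-distance $\ell$ of $x$. The Hamiltonian is $H=H_0+\eps V=\sum_xe_x$, where
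\[
e_x=h_x+\eps V_x,\qquad h_x=h(q_x,p_x),\qquad V_x=W(q_x)+\frac12\sum_{y\sim x}\Phi(q_x-q_y).
\]
We assume one of the following, for rotors and oscillators respectively:
\begin{align}
&q\in\R/2\pi\Z,\quad h=\tfrac12p^2,\quad W,\Phi\text{ trigonometric polynomials, }\Phi\text{ even};\tag{$H_R$}\label{HR}\\
&q\in\R,\quad h=\tfrac12p^2+\tfrac1{2\nu}q^{2\nu},\ \nu\in\{2,3,\dots\},\quad W\text{ a polynomial of degree}<2\nu,\quad\Phi(u)=\tfrac12u^2.\tag{$H_O$}\label{HO}
\end{align}
Fix $\beta>0$ and let $\mu\propto e^{-\beta H}dq\,dp$ be the Gibbs measure. Norms and inner products of functions refer to $\mu$. With $\{f,g\}=\sum_x(\partial_{q_x}f\,\partial_{p_x}g-\partial_{p_x}f\,\partial_{q_x}g)$, define the generators
\[
\G f=\{f,H\},\qquad\G_Ff=\{f,H_0\},\qquad\cS f=\sum_x(f\circ\iota_x-f),
\]
where $\iota_x$ changes the sign of $p_x$. We consider the stationary process with generator $\G+\varsigma\cS$, $\varsigma\ge0$, and initial law $\mu$. The case $\varsigma=0$ is the Hamiltonian dynamics.

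Let $x^1$ be the first coordinate of $x$. The total energy current in that direction, and the Green--Kubo conductivity at time $t$, are
\[
J=\G\sum_xx^1e_x,\qquad
\kappa_t(\eps,\varsigma)=\frac{\beta^2}{2t|\Lambda|}\,\E\Big(\int_0^tJ(s)\,ds\Big)^2 .
\]

\subsection{The Fast Flow}

The flow $\phi_t$ of $H_0$ acts on each site separately. In action-angle variables it is $\theta_x\mapsto\theta_x+\omega_xt$, with $\omega_x=\omega(I_x)$. For rotors, $I=p$ and $\omega(I)=I$. For oscillators, the scaling $(q,p)\mapsto(aq,a^\nu p)$ gives
\begin{equation}\label{eq:scaling}
I=c_1h^{(\nu+1)/2\nu},\qquad\omega(I)=c_2I^{(\nu-1)/(\nu+1)},\qquad q=I^{1/(\nu+1)}u(\theta),
\end{equation}
where $u$ is periodic and real analytic. We extend $\omega$ to negative $I$ as an odd function. In both cases $\omega:\R\to\R$ is strictly increasing and globally H\"older continuous.

\subsection{Notation and Main Theorem}

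Put $L=\log(1/\eps)$, and
\[
N=L/\log L\quad\text{under \ref{HR}},\qquad N=\sqrt{L/\log L}\quad\text{under \ref{HO}}.
\]
We write $\Var_z$ for the variance under $\mu$ conditional on all sites other than $z$, and $\cE(f)=-\langle f,\cS f\rangle$.

\begin{theorem}\label{thm:main}
Assume \ref{HR} or \ref{HO}. There are $c,C,\eps_0>0$, depending only on $d$, $\beta$ and the model, such that the following hold with $r=e^{-cLN}$, for all $\eps\in(0,\eps_0)$ and all finite $\Lambda$.
\begin{enumerate}[a.]
\item For all $t>0$ and $\varsigma\ge0$,
\[
\kappa_t(\eps,\varsigma)\le C\Big(\frac1t+\varsigma+r^2\min\Big\{t,\frac1\varsigma\Big\}\Big).
\]
In particular $\kappa_{1/r}(\eps,0)\le2Cr$, and $\limsup_{t\to\infty}\sup_\Lambda\kappa_t(\eps,\varsigma)\le2C\varsigma$ for every $\varsigma\ge r$.
\item If $\varsigma=0$, then for each $x\in\Lambda$,
\[
\mathbb P\Big(\sup_{0\le t\le1/r}|\omega_x(t)-\omega_x(0)|>\eps^c\Big)\le r .
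\]
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\delta$ and $n$ from Eq.~\ref{eq:parameters}, and choose $c$ so small that $r\ge\delta^{n/40}$ and $\eps^c\ge\delta^{1/2}$. Part b is then Lemma~\ref{lem:frozen}.

For part a, Theorem~\ref{thm:decomposition} and Lemma~\ref{lem:gibbs} give $J=\G U+R$ with
\[
\Var U\le2|\Lambda|,\qquad\cE(U)\le2\sum_z\E\Var_zU\le2|\Lambda|,\qquad\Var R\le2r^2|\Lambda|.
\]
Under $p\mapsto-p$ the current is odd and $\G$ reverses parity. We may therefore replace $U$ by its even part and $R$ by its odd part, which preserves the bounds. Dynkin's formula gives
\[
\int_0^tJ\,ds=U(t)-U(0)-M_t-\varsigma\int_0^t\cS U\,ds+\int_0^tR\,ds,\qquad\E M_t^2=2\varsigma t\,\cE(U).
\]
The increment of $U$ has second moment at most $4\Var U$. By Lemma~\ref{lem:variance}, the term with $\cS U$ has second moment at most $2\varsigma t\,\cE(U)$. The last term has second moment at most $t^2\Var R$. Since $-\cS\ge2$ on odd functions, Lemma~\ref{lem:variance} also bounds it by $t\Var R/\varsigma$. Adding these estimates proves part a.
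\end{proof}

\subsection{Change of Scale and High Temperature}

\begin{corollary}
Fix $m\in\R$. For $H=\sum_x(\frac12p_x^2+\frac m2q_x^2+\frac14q_x^4)+\frac12\sum_{x\sim y}(q_x-q_y)^2$ at a large temperature $T$, the conductivity of the Hamiltonian dynamics satisfies, uniformly in $\Lambda$ and $t$,
\[
\kappa_t\le\frac Ct+Ct\exp\Big(-c\,\frac{(\log T)^{3/2}}{\sqrt{\log\log T}}\Big).
\]
\end{corollary}

\begin{proof}
The substitution $q=T^{1/4}q'$, $p=T^{1/2}p'$, $t=T^{-1/4}t'$ leads to \ref{HO} with $\nu=2$, $\beta=1$ and $\eps=T^{-1/2}$. It gives $\kappa_t=T^{1/4}\kappa_{t'}(\eps,0)$. Apply Theorem~\ref{thm:main} and absorb the factor $T^{1/2}$ in the exponential.
\end{proof}

\section{Preliminary Estimates}\label{sec:prelim}

The analysis uses the parameters
\begin{equation}\label{eq:parameters}
\delta=\eps^\alpha,\qquad n=\lfloor bN\rfloor,\qquad K=L^6,\qquad\delta_1=L^3\delta .
\end{equation}
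Constants $c,C$ in this section and the next do not depend on $\alpha,b,\eps$ or $\Lambda$. The symbol $D^s$ denotes any derivative of order $s$ in $(q,p)$. In a pointwise estimate for a function of the sites in a ball, we put $Y=\delta^{-1}(1+\max h_y)$, with the maximum over that ball.

Only finitely many constants $C$ occur. We first fix $\alpha\in(0,1/2)$ so small that, for each of them and for small $\eps$,
\begin{equation}\label{eq:alpha}
\eps Y^{2C}\le\eps^{1/2}\qquad\text{whenever }Y\le2\delta^{-2}.
\end{equation}
We then fix $b$ by Lemma~\ref{lem:parameters}, and finally take $\eps$ small. Thus $n\to\infty$ as $\eps\to0$, $n\le L$, and any fixed power of $L$ is below any fixed power of $1/\delta$. In particular, a factor $L^{Cj}$ can be absorbed in $Y^j$.

Let $\K$ be the set of nonzero $k\in\Z^\Lambda$ with $|k|_1\le K$ whose support has at most $(2d+1)n$ sites and diameter at most $4n$. A vector $k\in\K$ is \emph{active} at $I$ if $|k\cdot\omega(I)|\le\delta_1$. A site $x$ is \emph{resonant} if some active vector is supported in $B(x,2n)$.

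Fix an even function $\rho:\R\to[0,1]$ of Gevrey class 2, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. Then $|\rho^{(s)}|\le C^{s+1}s!^2$, and $\rho(\lambda)=\int e^{i\lambda t}a(t)\,dt$ with $a$ even and $|a(t)|\le Ce^{-2c_0\sqrt{|t|}}$ for some $c_0>0$.

\subsection{Estimates with the Fast Flow}

\begin{lemma}\label{lem:flow}
For each $x$ there is a smooth real function $\bar V_x$, depending on the same sites as $V_x$, such that:
\begin{enumerate}[(i)]
\item $|D^s(\bar V_x\circ\phi_t)|\le((1+|t|)Y)^{C(s+1)}$ for $s\le3n$ and $t\in\R$;
\item $|D^s(V_x-\bar V_x)|\le e^{-cL^3}Y^C$ for $s\le1$;
\item the $k$-th Fourier coefficient of $\bar V_x$ in the angles vanishes on the open set where $|k_y|>C\max\{L^3,\delta/|\omega_y|\}$ for some $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under \ref{HR} take $\bar V_x=V_x$. Assume \ref{HO} and consider one site. The functions $e^{\pm i\theta}$ and the fixed powers of $I$ are analytic away from the origin and homogeneous under the scaling. By Cauchy's estimates, their derivatives of order $s$ are at most $(C(s+1)(h+h^{-1}))^{C(s+1)}$. Since $q\circ\phi_t=I^{1/(\nu+1)}u(\theta+\omega t)$, the chain rule gives
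\begin{equation}\label{eq:qt}
|D^s(q\circ\phi_t)|\le\big(C(s+1)(1+|t|)(1+h)\big)^{C(s+1)}
\end{equation}
when $h\ge a_t^{2\nu}$, where $a_t=c(1+|t|)^{-1/(\nu-1)}$. When $h<a_t^{2\nu}$, rescale by $a_t$. The energy is then at most one and the time is at most $c^{\nu-1}$. For small $c$, the rescaled solution is holomorphic and bounded on a unit polydisc around its initial condition. Cauchy's estimates give Eq.~\ref{eq:qt} again.

Write $u=\sum u_ke^{ik\theta}$, so that $|u_k|\le Ce^{-c|k|}$, and set
\[
\bar q=q-\sum_{|k|>L^3}\big(1-\rho(k\omega/\delta)\big)\,u_k\,I^{1/(\nu+1)}e^{ik\theta}.
\]
The $k$-th term vanishes unless $\omega\ge\delta/(2|k|)$, and there $h^{-1}\le(C|k|/\delta)^C$. After composition with $\phi_t$, its derivatives of order $s$ are at most
\[
e^{-c|k|}\big(C(s+1)|k|(1+|t|)Y\big)^{C(s+1)}.
\]
Summing over $k$ shows that $\bar q$ is smooth and satisfies the analogues of (i) and (ii). Its $k$-th coefficient vanishes where $|k|>\max\{L^3,\delta/\omega\}$. Define $\bar V_x$ by substituting $\bar q_y$ for each $q_y$ in the polynomial $V_x$.
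\end{proof}

We write $\bar V=\sum_x\bar V_x$.

\subsection{Estimates using the Poisson Equation}

The fast flow is not mixing, so a centered function need not have a corrector. We solve the Poisson equation after removing the low frequencies. Define
\[
\Pi f=\int_\R\delta\,a(\delta t)\,f\circ\phi_t\,dt,\qquad
Qf=\int_\R a_1(\delta t)\,f\circ\phi_t\,dt,\qquad
a_1(t)=\operatorname{sgn}(t)\int_{|t|}^\infty a(s)\,ds .
\]
The derivative of $a_1$ is the Dirac mass at zero minus $a$. Integration by parts therefore gives
\begin{equation}\label{eq:poisson}
\G_FQf=-(f-\Pi f).
\end{equation}
The operator $\Pi$ multiplies the $k$-th Fourier coefficient by $\rho(k\cdot\omega/\delta)$. Neither operator enlarges the set of sites on which a function depends.

\begin{lemma}\label{lem:normal}
There are formal power series $Z=\sum_{j\ge1}\eps^j\sum_xZ_{j,x}$ and $\T=\mathrm{id}+\sum_{j\ge1}\eps^j\T_j$, with differential operators $\T_j$, such that
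\[
\T\{f,g\}=\{\T f,\T g\},\qquad\T(H_0+Z)=H_0+\eps\bar V.
\]
For $j\le n$ they have the following properties.
\begin{enumerate}[(i)]
\item $Z_{j,x}$ is smooth, depends on the sites in $B(x,2j)$, and $|D^sZ_{j,x}|\le Y^{C(j+s)}$ for $s\le n+1$.
\item Let $f$ depend on $B(x,\ell)$ with $\ell\le20n^2$, and let $|D^sf|\le Y^{C(i+s+1)}$ for $s\le n+1$. Then $\T_jf$ depends on $B(x,\ell+2j)$, and $|D^s\T_jf|\le Y^{C'(i+j+1)}$ for $s\le1$.
\item If the $k$-th Fourier coefficient of $Z_{j,x}$ is nonzero at $I$, then $k$ is a linear combination of vectors that are active at $I$ and supported in $B(x,2n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ad_\chi=\{\chi,\cdot\}$. Define formal series $F$, $\chi=QF$ and $Z=\Pi F$, without constant terms, by
\begin{equation}\label{eq:recursion}
F=\sum_{l\ge0}\frac1{l!}\ad_\chi^l(\eps\bar V)+\sum_{l\ge2}\frac1{l!}\ad_\chi^{l-1}(Z-F).
\end{equation}
The coefficient $F_j$ is determined by those of lower order. Eq.~\ref{eq:poisson} says that $\ad_\chi H_0=Z-F$. Hence $e^{\ad_\chi}(H_0+\eps\bar V)=H_0+Z$. We take $\T=e^{-\ad_\chi}$, which preserves brackets by the Jacobi identity.

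Because $\phi_t$ is symplectic, each of $F_j,\chi_j,Z_j$ is a finite sum of integrals
\begin{equation}\label{eq:monomial}
\int_{\R^j}M(\bar V\circ\phi_{t_1},\dots,\bar V\circ\phi_{t_j})\,m_M(dt),
\end{equation}
where $M$ is an iterated bracket of its $j$ entries and $m_M$ is a signed measure. Call
\[
\sum_M\int\exp\big(c_0\sqrt{\delta\max_i|t_i|}\big)\,|m_M|(dt)
\]
the mass of this representation. Mass is submultiplicative under brackets. The operators $\Pi$, $\Pi-\mathrm{id}$ and $Q$ multiply it by at most $\lambda=C/\delta$. By Eq.~\ref{eq:recursion}, the generating series $w(z)$ of the masses of the $F_j$ is dominated coefficientwise by
\[
ze^{\lambda w}+e^{\lambda w}-1-\lambda w .
\]
At $z=1/(8\lambda^2)$, this expression is at most $1/(2\lambda^2)$ whenever $0\le w\le1/(2\lambda^2)$. By induction, all partial sums of $w$ at this point obey that bound. So $F_j,\chi_j,Z_j$ have mass at most $(C/\delta)^{3j}$.

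Expand the $i$-th entry of Eq.~\ref{eq:monomial} as $\sum_{x_i}\bar V_{x_i}\circ\phi_{t_i}$. A term vanishes unless the supports of its entries form a connected family. Let $Z_{j,x}$ collect the terms of $Z_j$ with $x_1=x$. There are at most $L^{Cj}$ choices of the other sites, and each term depends on at most $(2d+1)j$ sites, all in $B(x,2j)$.

A derivative of order $s$ of such a term is a sum of at most $L^{C(j+s)}$ products of derivatives of the entries, of total order $2(j-1)+s$. By Lemma~\ref{lem:flow} it is at most $((1+\max|t_i|)Y)^{C(j+s)}$. For $l\ge1$ and $t\ge0$ we have $(1+t)^l\le(Cl^2/\delta)^le^{c_0\sqrt{\delta t}}$. This justifies differentiation under the integrals and proves (i).

The operator $\T_j$ is a sum of at most $2^j$ products $\ad_{\chi_{j_1}}\cdots\ad_{\chi_{j_l}}$ with $j_1+\dots+j_l=j$, whose coefficients are bounded by one. The same count, with $f$ as one more entry, proves (ii).

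For (iii), fix $x_1,\dots,x_j$. The corresponding term of $Z_j$ is $\Pi$ applied to the corresponding term of $F_j$. So each of its modes satisfies $|k\cdot\omega|\le\delta$. Computing brackets in action-angle variables and using Lemma~\ref{lem:flow}(iii) gives $|k_y|\le Cn\max\{L^3,\delta/|\omega_y|\}$.

Call $y$ cold if $|\omega_y|<\delta/L^3$. The unit vector at a cold site is active, and $|k_y\omega_y|\le Cn\delta$ there. Let $k'$ be $k$ with its cold entries set to zero. Then $|k'|_1\le Cn^2L^3\le K$ and $|k'\cdot\omega|\le\delta+Cn^2\delta\le\delta_1$. Hence $k'$ is zero or active.
\end{proof}

\subsection{Estimates of the Gibbs Measure}

\begin{lemma}\label{lem:gibbs}
For each $S\subset\Lambda$, the marginal of $\mu$ on $S$ has density at most $C^{|S|}\exp(-c\sum_{x\in S}h_x)$. Moreover $\Var f\le2\sum_z\E\Var_zf$ for all $f\in L^2(\mu)$.
\end{lemma}

\begin{proof}
The first claim is immediate for rotors, since $V_x$ is bounded. For oscillators, let $m=\max_x\E q_x^{2\nu}$. The identity $\beta\E[q_x\partial_{q_x}H]=1$ gives $m\le\beta^{-1}+C\eps(1+m)$, so $m\le C$ in every volume. As $\Phi\ge0$, the marginal density is at most
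\[
\frac{\mathcal Z_{\Lambda\setminus S}}{\mathcal Z_\Lambda}\exp\Big(-\beta\sum_{x\in S}\big(h_x+\eps W(q_x)\big)\Big),
\]
where $\mathcal Z$ denotes the partition function. Restrict the variables in $S$ to the unit square, and use Jensen's inequality with the moment bound in $\Lambda\setminus S$. This gives $\mathcal Z_\Lambda\ge c^{|S|}\mathcal Z_{\Lambda\setminus S}$.

For the second claim we use \cite[Theorem 2.1]{Wu06}. Consider a measure with finite second moments on a finite product of Polish metric spaces. Let $c_{zy}$ be the Lipschitz constant, in the Wasserstein distance $W_1$, of the conditional law at $z$ as a function of the variable at $y$. The theorem states that if $(c_{zy})$ has spectral radius $\varrho<1$, then $(1-\varrho)\Var f\le\sum_z\E\Var_zf$.

It thus suffices to show that $c_{zy}\le C\eps$ for $z\sim y$. For rotors this holds with the discrete metric. For oscillators, the neighbors enter the conditional law only through the factor $\exp(\tau q_z)$, where $\tau=\beta\eps\sum_{y\sim z}q_y$. The remaining potential is a bounded perturbation of a uniformly convex one. The tilted laws therefore satisfy a Poincar\'e inequality uniformly in $\tau$. For a $1$-Lipschitz $f$ we get $|\partial_\tau\E_\tau f|=|\operatorname{Cov}_\tau(f,q_z)|\le C$, as required.
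\end{proof}

Let $\mathcal N_x$ be the set of $k\in\K$ supported in $B(x,L^3)$ with $|k\cdot\omega|\le\delta^{1/2}$. Define the open set
\[
\cO_x=\{\dim\operatorname{span}\mathcal N_x<n\}\cap\{h_y<1/\delta\text{ for all }y\in B(x,L^3)\}.
\]
A function of the sites in $B(x,L^3)$ is called \emph{moderate} if it is bounded by $Y^C(1+\eps Y^C)^{Cn}$.

\begin{lemma}\label{lem:probability}
We have $\mu(\mathcal N_x\ne\emptyset)\le\delta^{1/4}$ and $\mu(\cO_x^c)\le\delta^{n/4}$. If $f$ is moderate, then $\E[f^4;Y>2\delta^{-2}]\le e^{-c/\delta}$. If in addition $|f|\le\eps^{n/3}$ on $\cO_x$, then $\|f\|_2\le\delta^{n/10}$.
\end{lemma}

\begin{proof}
Let $k_1,\dots,k_j\in\K$ be linearly independent, and let $S$ be the union of their supports. By Lemma~\ref{lem:gibbs} and Eq.~\ref{eq:scaling}, the frequencies in $S$ have joint density at most $C^{|S|}\exp(-c\sum|\omega_y|)$. The matrix with rows $k_i$ has a nonzero integer $j\times j$ minor. Integrating first over the corresponding $j$ frequencies gives
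\[
\mu\big(|k_i\cdot\omega|\le\delta^{1/2}\text{ for all }i\big)\le(C^n\delta^{1/2})^j.
\]
At most $L^{Cn}$ vectors of $\K$ are supported in $B(x,L^3)$. By Lemma~\ref{lem:parameters}, $\mu(\dim\operatorname{span}\mathcal N_x\ge j)\le\delta^{3j/8}$. The exponential tails of the $h_y$ now give the first three claims.

Where $Y\le2\delta^{-2}$, a moderate function is at most $\delta^{-C}$, by Eq.~\ref{eq:alpha}. Hence $\|f\|_2\le\eps^{n/3}+\delta^{n/8-C}+e^{-c/\delta}\le\delta^{n/10}$.
\end{proof}

\section{Confinement, Conserved Quantities and Decomposition of the Current}\label{sec:main}

By Lemma~\ref{lem:normal}, the normal form moves the actions only along active vectors. We first show that such motion cannot go far. The set it can reach then provides test functions that commute with the normal form. In this section $|\cdot|$ is the Euclidean norm on $\R^\Lambda$, and $P_\Gamma$ is the orthogonal projection onto a subspace $\Gamma$.

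\begin{definition}[Admissible Path]
Let $\K'\subset\K$. A polygonal path $I(t)$ in $\R^\Lambda$ is $\K'$-admissible if each of its finitely many closed segments is parallel to some $k\in\K'$ with $|k\cdot\omega(I(t))|<2\delta_1$ throughout that segment.
\end{definition}

The next lemma rests on the known fact that diagonally weighted projections are bounded independently of the weights \cite{Ste89,BT90}.

\begin{lemma}\label{lem:projection}
Let $G=1$ under \ref{HR} and $G=nK^n$ under \ref{HO}. If $\Gamma$ is spanned by at most $n$ vectors of $\K$ and $I'-I\in\Gamma$, then $\Delta=\omega(I')-\omega(I)$ satisfies $|\Delta|\le G|P_\Gamma\Delta|$.
\end{lemma}

\begin{proof}
For rotors $\Delta\in\Gamma$. In general, strict monotonicity gives $\Delta=\mathsf D(I'-I)$ for a positive diagonal matrix $\mathsf D$. Let the rows of $\mathsf B$ be a basis $k_1,\dots,k_j\in\K$ of $\Gamma$. Then $\Delta=\mathsf D\mathsf B^*(\mathsf B\mathsf D\mathsf B^*)^{-1}\mathsf B\Delta$. For a unit vector $v$, let $\mathsf B^i$ be $\mathsf B$ with row $i$ replaced by $v$. Cramer's rule and the Cauchy--Binet formula give
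\[
v\cdot\Delta=\sum_{i=1}^j(k_i\cdot\Delta)\,
\frac{\sum_S\det\mathsf D_S\,\det\mathsf B_S\,\det\mathsf B^i_S}{\sum_S\det\mathsf D_S\,(\det\mathsf B_S)^2},
\]
where $S$ runs over sets of $j$ columns. Since $\det\mathsf B_S$ is an integer, $|\det\mathsf B_S|\le(\det\mathsf B_S)^2$. Hadamard's inequality gives $|\det\mathsf B_S^i|\le K^{j-1}$. Finally $|k_i\cdot\Delta|\le K|P_\Gamma\Delta|$.
\end{proof}

\begin{lemma}\label{lem:confinement}
Suppose that the vectors $k\in\K'$ with $|k\cdot\omega(I)|\le\frac12\delta^{1/2}$ span a space of dimension less than $n$. Then every $\K'$-admissible path starting at $I$ satisfies $|\omega(I(t))-\omega(I)|\le\delta^{3/4}$.
\end{lemma}

\begin{proof}
We use resonant zones weighted by volume, as in \cite{Pos93}. Let $\Gamma$ be a subspace of dimension $j\le n$ spanned by vectors of $\K'$. Let $|\Gamma|$ be the least volume of a parallelepiped formed by a basis of $\Gamma$ taken from $\K'$, with $|\{0\}|=1$. Then $1\le|\Gamma|\le K^j$. Put
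\[
A=10GK,\qquad r_\Gamma=2\delta_1A^j/|\Gamma|\ge2\delta_1 .
\]
The \emph{zone} of $\Gamma$ is the set where $|P_\Gamma\omega|\le r_\Gamma$. Extending a minimal basis shows that
\begin{equation}\label{eq:volumes}
|\Gamma+\R k|\le|\Gamma|\operatorname{dist}(k,\Gamma)\quad(k\in\K'\setminus\Gamma),\qquad
r_{\Gamma'}\le\frac KAr_\Gamma\quad(\Gamma'\subsetneq\Gamma).
\end{equation}

\emph{Claim.} Suppose that an admissible path meets the zone of a subspace $\Gamma$ of dimension $j<n$, and meets no zone of dimension $j+1$. Then it stays in a translate of $\Gamma$, and $|P_\Gamma\omega|\le2r_\Gamma$ along it. By Lemma~\ref{lem:projection}, its frequencies then form a set of diameter at most $4Gr_\Gamma$.

We argue by induction on $j$, for all families $\K'$ at once. Let $\omega^0$ be the frequency at a time $t_0$ when the path is in the zone. Suppose that $|k\cdot\omega^0|\le5GKr_\Gamma$ for some $k\in\K'\setminus\Gamma$. Then Eq.~\ref{eq:volumes} gives
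\[
|P_{\Gamma+\R k}\,\omega^0|\le r_\Gamma+\frac{5GKr_\Gamma+Kr_\Gamma}{\operatorname{dist}(k,\Gamma)}
\le\frac{7GKr_\Gamma}{\operatorname{dist}(k,\Gamma)}\le r_{\Gamma+\R k},
\]
which is excluded. So $|k\cdot\omega^0|>5GKr_\Gamma$ for all such $k$.

Follow the path from $t_0$, in either direction, for as long as it stays in $I(t_0)+\Gamma$ with $|P_\Gamma\omega|\le2r_\Gamma$. On this closed interval $|\omega-\omega^0|\le3Gr_\Gamma$, by Lemma~\ref{lem:projection}. Hence $|k\cdot\omega|>2GKr_\Gamma\ge2\delta_1$ for $k\in\K'\setminus\Gamma$, and only directions in $\Gamma$ are available. The interval can therefore end before the path does only when $|P_\Gamma\omega|=2r_\Gamma$. For $j=0$ this is impossible.

For $j>0$ it would give a subpath along which $|P_\Gamma\omega|$ goes from $\frac32r_\Gamma$ to $2r_\Gamma$ and stays between these values. This subpath is $(\K'\cap\Gamma)$-admissible and avoids the zone of $\Gamma$. Let $\Gamma'\subsetneq\Gamma$ have the largest dimension among the subspaces of $\Gamma$ whose zones it meets. By induction, its frequencies have diameter at most $4Gr_{\Gamma'}\le\frac25r_\Gamma$. This contradiction proves the claim.

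Now stop a path from $I$ when $|\omega-\omega(I)|$ first equals $\delta^{3/4}$, if that happens. By Lemma~\ref{lem:parameters}, $2\delta_1A^n\le\delta^{3/4}$. If the stopped path met a zone of dimension $n$, then $n$ independent vectors would satisfy $|k\cdot\omega(I)|\le2K\delta^{3/4}\le\frac12\delta^{1/2}$. So it meets no such zone. Apply the claim with the largest $j<n$ for which a zone is met. The diameter is at most $8G\delta_1A^{n-1}<\delta^{3/4}$, so the path is never stopped.
\end{proof}

\begin{lemma}\label{lem:test}
For each $y$ there is a function $\Omega_y$ of the actions in $B(y,20n^2)$, smooth in $(q,p)$, with
\[
|\Omega_y-\omega_y|\le4\delta^{3/4},\qquad|D^s\Omega_y|\le Y^{C(s+1)}\quad(s\le n+1).
\]
If $y\in B(x,L^3/2)$, then $\{\Omega_y,Z_{j,z}\}=0$ on $\cO_x$ for all $z$ and all $j\le n$.
\end{lemma}

\begin{proof}
Let $\K_y$ consist of the vectors of $\K$ supported in $B(y,20n^2)$. Let $\Omega^*(I)$ be the supremum of $\omega(I'_y)$ over the endpoints $I'$ of $\K_y$-admissible paths from $I$, including the constant path. Small translates of an admissible path are admissible, so $\Omega^*$ is lower semicontinuous. Paths can be reversed, so $\Omega^*$ is constant along them. Put
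\[
\Omega^0=\min\big\{\Omega^*,\ \omega_y1_{\{|\omega_y|\ge2\delta_1\}}+2\delta^{3/4}\big\}.
\]
Then $|\Omega^0-\omega_y|\le3\delta^{3/4}$.

By H\"older continuity there is $\sigma\ge\delta^C$ such that changing an action by at most $\sigma$ changes its frequency by at most $\delta/K$. Let $\Omega_y$ be the convolution of $\Omega^0$, in each action of $B(y,20n^2)$, with the probability density proportional to $\rho(\cdot/\sigma)$. The first bound follows. Derivatives of order $s\le n+1$ in the actions are at most $Y^{C(s+1)}$.

The unit vectors of the ball belong to $\K_y$. So $\Omega^0$ is constant in $I_z$ where $|\omega_z|<2\delta_1$, and $\Omega_y$ is constant in $I_z$ where $|\omega_z|\le\delta_1$. For oscillators, the chain rule therefore involves derivatives of $I_z$ only where $h_z\ge\delta^C$. This proves smoothness and the second bound.

Let $I$ be the action vector of a point of $\cO_x$. We show that $k\cdot\nabla\Omega_y(I)=0$ for every $k$ active at $I$. Consider the balls $B(y,10ni)$ for $1\le i\le n$. Say that a vector crosses a ball if its support meets both the ball and its complement. Vectors of $\K$ that cross different balls have disjoint supports. Since $\mathcal N_x$ has rank less than $n$, one of the balls, say $B^*$, is crossed by no vector of $\mathcal N_x$.

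Let $I'$ satisfy $|\omega(I')-\omega(I)|_\infty\le2\delta/K$. Lemma~\ref{lem:confinement} applies at $I'$ with $\K'=\K_y$. It shows that $\Omega^0(I')=\Omega^*(I')$. It also shows that each direction $k'$ used by a path from $I'$ satisfies
\[
|k'\cdot\omega(I)|\le2\delta_1+K\delta^{3/4}+2\delta\le\delta^{1/2}.
\]
So $k'$ lies in $\mathcal N_x$, evaluated at $I$, and does not cross $B^*$. Deleting the segments supported outside $B^*$ leaves an admissible path with the same final actions in $B^*$. Thus, for such $I'$, the value $\Omega^0(I')$ depends only on the actions in $B^*$.

Now let $k$ be active at $I$, let $|v|_\infty\le\sigma$, and let $|t|$ be small, uniformly in $v$. If $k\in\K_y$, the segment from $I+v$ to $I+v+tk$ is admissible. If $k\notin\K_y$, its support misses $B^*$. In both cases $\Omega^0(I+v+tk)=\Omega^0(I+v)$. Integrating over $v$ gives $k\cdot\nabla\Omega_y(I)=0$.

By Lemma~\ref{lem:normal}(iii), every Fourier coefficient of $\{\Omega_y,Z_{j,z}\}$ then vanishes at $I$. Points where an oscillator has zero action are covered by continuity.
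\end{proof}

We now perturb these test functions, and the energies, by the correctors. Write $[\cdot]_n$ for the sum of the terms of order at most $n$ in a formal series. Define
\[
g_y=h_y+\sum_{j\ge1}\eps^jZ_{j,y},\qquad
\hat e_y=[\T g_y]_n+\eps(V_y-\bar V_y),\qquad
\hat\Omega_y=[\T\Omega_y]_n .
\]

\begin{lemma}\label{lem:perturbed}
\begin{enumerate}[(i)]
\item $\sum_y\hat e_y=H$. The functions $\hat e_y$ and $\hat\Omega_y$ depend on $B(y,2n)$ and $B(y,22n^2)$ respectively. They and their first derivatives are moderate. Where $Y\le2\delta^{-2}$,
\[
|\hat e_y-e_y|\le4\eps^{1/2},\qquad|\hat\Omega_y-\omega_y|\le5\delta^{3/4}.
\]
\item Let $y,z\in B(x,L^3/2)$. On $\cO_x$ we have $|\G\hat\Omega_y|\le\eps^{n/2}$. At the points of $\cO_x$ where neither $y$ nor $z$ is resonant, $|\{\hat e_y,\hat e_z\}|\le\eps^{n/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity in (i) follows from $\T(H_0+Z)=H_0+\eps\bar V$. By Lemmas~\ref{lem:normal} and \ref{lem:test}, the terms of order $j$ in $[\T g_y]_n$ and $\hat\Omega_y$ are at most $\eps^jY^{C(j+1)}$. The same holds for their first derivatives and for the brackets below. For $j\ge1$ and $Y\le2\delta^{-2}$ this is at most $\eps^{j/2}$, by Eq.~\ref{eq:alpha}. On the same set, terms containing $V_y-\bar V_y$ contribute at most $\eps^n$, by Lemma~\ref{lem:flow}(ii). This proves (i).

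Up to order $n$, the bracket $\{\hat\Omega_y,H_0+\eps\bar V\}$ agrees with $\T\{\Omega_y,H_0+Z\}$. These terms vanish on $\cO_x$ by Lemma~\ref{lem:test}, because $\cO_x$ is open and the $\T_j$ are differential operators.

Likewise, $\{[\T g_y]_n,[\T g_z]_n\}$ agrees up to order $n$ with $\T\{g_y,g_z\}$. The set where neither site is resonant is open. There $[g_y]_n$ and $[g_z]_n$ depend only on the actions, by Lemma~\ref{lem:normal}(iii), so these terms vanish too. In both cases what remains is at most $2\eps^{(n+1)/2}+\eps^n\le\eps^{n/2}$.
\end{proof}

The corrected energies are thus exchanged only near resonant sites, up to a negligible error. In the first moment $\sum x^1e_x$, we now assign a single position to all sites of a resonant cluster.

\begin{theorem}\label{thm:decomposition}
There are smooth functions $U,R\in L^2(\mu)$ with $J=\G U+R$ and
\[
\sum_z\E\Var_zU\le|\Lambda|,\qquad\sum_z\E\Var_zR\le\delta^{n/10}|\Lambda|.
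\]
\end{theorem}

\begin{proof}
Define
\[
s_y=1-\rho\Big(\sum_k\rho\big(k\cdot\hat\Omega/\delta^{2/3}\big)\Big)\in[0,1],
\]
where the sum is over $k\in\K$ supported in $B(y,2n)$. Where $Y\le2\delta^{-2}$ we have $|k\cdot(\hat\Omega-\omega)|\le5K\delta^{3/4}$. Consequently, on that set,
\begin{equation}\label{eq:marks}
\begin{aligned}
&s_y=1\ \text{ if $y$ is resonant},\\
&s_y>0\ \text{ only if $|k\cdot\omega|\le\delta^{1/2}$ for some $k\in\K$ supported in $B(y,2n)$.}
\end{aligned}
\end{equation}

For a fixed point of phase space, mark each site $y$ independently with probability $s_y$. Join two sites if they are within distance $4n$ and at least one of them is marked. If the cluster of $y$ has diameter at most $40n^2$, give $y$ the smallest first coordinate in that cluster. Otherwise give it $y^1$. Let $\xi_y$ be the expectation of this number over the marks.

Then $\xi_y$ is a polynomial in the $s_z$ with $z\in B(y,44n^2)$, affine in each of them. It satisfies $|\xi_y-y^1|\le40n^2$ and $|\partial\xi_y/\partial s_z|\le80n^2$. Put
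\[
U=\sum_y\big(y^1e_y-\xi_y\hat e_y\big).
\]
Since $H=\sum_z\hat e_z$ and the bracket is antisymmetric, $J=\G U+R$ with
\[
R=\sum_yR_y,\qquad R_y=(\G\xi_y)\,\hat e_y+\frac12\sum_{z\in B(y,4n)}(\xi_y-\xi_z)\{\hat e_y,\hat e_z\}.
\]
Each $R_y$ depends on the sites in $B(y,L^3/2)$. The chain rule and Lemma~\ref{lem:parameters} give
\begin{equation}\label{eq:xi}
|\G\xi_y|\le\delta^{-1}\max_{z\in B(y,46n^2)}|\G\hat\Omega_z|.
\end{equation}
In particular $R_y$ is moderate.

We next bound $R_y$ on $\cO_y$. There the cluster of $y$ lies in $B(y,20n^2)$ for almost every marking. To see this, consider a path in the cluster that leaves this ball. Consecutive marked sites on it are at most $8n$ apart. So the path has a marked site in each shell
\[
\{z:\ 20ni+4n<|z-y|_\infty\le20ni+12n\},\qquad0\le i<n.
\]
By Eq.~\ref{eq:marks}, these sites give $n$ vectors of $\mathcal N_y$ with disjoint supports. This is impossible on $\cO_y$.

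Now let $z\in B(y,4n)$. If $y$ or $z$ is resonant, it is marked almost surely. The two sites then lie in one cluster of diameter at most $40n^2$, so $\xi_y=\xi_z$. If neither is resonant, then $|\{\hat e_y,\hat e_z\}|\le\eps^{n/2}$. Together with Eq.~\ref{eq:xi} and Lemma~\ref{lem:perturbed}, this gives $|R_y|\le\delta^{-C}\eps^{n/2}\le\eps^{n/3}$ on $\cO_y$.

Lemma~\ref{lem:probability} now yields $\|R_y\|_2\le\delta^{n/10}$. At most $L^C$ of the $R_y$ depend on a given site $z$. Hence $\E\Var_zR\le L^C\delta^{n/5}\le\delta^{n/10}$.

It remains to estimate $U$. Fix $z$. Since $\sum_y(e_y-\hat e_y)=0$,
\[
U=\sum_y(y^1-z^1)(e_y-\hat e_y)+\sum_y(y^1-\xi_y)\hat e_y .
\]
Only terms with $y\in B(z,L^3)$ depend on the site $z$. Lemmas~\ref{lem:gibbs}, \ref{lem:probability} and \ref{lem:perturbed} give $\|e_y-\hat e_y\|_4\le C\eps^{1/2}$ and $\|\hat e_y\|_4\le C$. Also $\xi_y=y^1$ unless $s_w>0$ for some $w\in B(y,4n)$. By Eq.~\ref{eq:marks} and Lemma~\ref{lem:probability}, this event has probability at most $2\delta^{1/4}$. Therefore $\E\Var_zU\le L^C(\eps+\delta^{1/8})\le1$.
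\end{proof}

\begin{lemma}\label{lem:frozen}
Let $\varsigma=0$ and $\tau=\delta^{-n/40}$. For each $x$,
\[
\mathbb P\Big(\sup_{0\le t\le\tau}|\omega_x(t)-\omega_x(0)|>\delta^{1/2}\Big)\le\delta^{n/40}.
\]
\end{lemma}

\begin{proof}
Lemmas~\ref{lem:probability} and \ref{lem:perturbed} give $\|\G\hat\Omega_x\|_2\le\delta^{n/10}$. By stationarity and Markov's inequality, $\hat\Omega_x$ stays within $\delta$ of its initial value on $[0,\tau]$, except with probability $\tau\delta^{n/10-1}$.

For small $c$, Lemma~\ref{lem:gibbs} gives
\[
\E\sup_{t\le\tau}e^{ch_y(t)}\le\E e^{ch_y}+\tau\,\E|\G e^{ch_y}|\le C\tau .
\]
So $h_y(t)<1/\delta$ for all $y\in B(x,L^3)$ and $t\le\tau$, except with probability $L^C\tau e^{-c/\delta}$. On that event $|\hat\Omega_x-\omega_x|\le5\delta^{3/4}$ throughout $[0,\tau]$. Finally $\delta+10\delta^{3/4}\le\delta^{1/2}$, and the two exceptional probabilities add up to less than $\delta^{n/40}$.
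\end{proof}

\section{Remark on the Conditions and the Timescale}\label{sec:remark}

\subsection{Counter Example}

The dependence of the frequency on the action cannot be dropped. Take $\nu=1$ and $W=0$ in \ref{HO}, let $\Lambda$ be a cube, and let $\mathsf e$ be the first unit vector of $\Z^d$. Up to boundary terms,
\[
J=\frac\eps2\sum_xp_x(q_{x-\mathsf e}-q_{x+\mathsf e}).
\]
The difference operator here is antisymmetric and commutes with the lattice Laplacian. So $\G J$ consists of boundary terms only. As the cube grows at fixed $t$, one recovers the well known ballistic behavior $\liminf\kappa_t(\eps,0)\ge c\eps^2t$.

\subsection{What Remains Open}

Theorem~\ref{thm:main} does not bound the limit $t\to\infty$ of the conductivity of the infinite lattice when $\varsigma=0$. The same limitation is present in \cite{DH15}, and we know of no proof that this limit is finite. At infinite time and without noise, the theorem gives only a bound on the Drude weight,
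\[
\limsup_{t\to\infty}\ \sup_\Lambda\ t^{-1}\kappa_t(\eps,0)\le Cr^2 .
\]
We do not claim that the exponents $2$ and $3/2$ are optimal. The difference between them comes entirely from the constant $G$ in Lemma~\ref{lem:projection}.

\appendix
\section{Appendix}

\begin{lemma}\label{lem:parameters}
Given $\alpha$ and $C$, there is $b\in(0,1)$ such that, for small $\eps$,
\[
L^{Cn}\le\delta^{-1/8},\qquad2\delta_1(10GK)^n\le\delta^{3/4}.
\]
\end{lemma}

\begin{proof}
We have $n\log L\le bL$ in both cases, and $n^2\log L\le b^2L$ under \ref{HO}. Also $(10GK)^n$ is at most $L^{7n}$ under \ref{HR} and at most $L^{14n^2}$ under \ref{HO}. Take $b=\alpha/(8\max\{C,14\})$. Then $L^{Cn}$ and $(10GK)^n$ are both at most $e^{\alpha L/8}=\delta^{-1/8}$. Finally $2L^3\delta^{7/8}\le\delta^{3/4}$.
\end{proof}

The following is a standard variance bound; compare \cite[Chapter 2]{KLO12}.

\begin{lemma}\label{lem:variance}
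If $w\in L^2(\mu)$ and $\langle w,f\rangle^2\le M\varsigma\,\cE(f)$ for all $f\in L^2(\mu)$, then $\E\big(\int_0^tw(s)\,ds\big)^2\le2Mt$.
\end{lemma}

\begin{proof}
Let $f_s=\int_0^se^{v(\G+\varsigma\cS)}w\,dv$. The second moment equals $2X$, where $X=\int_0^t\langle w,f_s\rangle\,ds$. Since $\G$ is skew-adjoint and $\cS$ is bounded,
\[
\tfrac12\partial_s\|f_s\|_2^2=\langle w,f_s\rangle-\varsigma\cE(f_s).
\]
Hence $\int_0^t\varsigma\cE(f_s)\,ds\le X$. The assumption and the Cauchy--Schwarz inequality then give $X^2\le MtX$.
\end{proof}

\end{document}
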